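\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Span}{span}

\title{An elementary bound on the singularity probability\\ of discrete random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an $n$ by $n$ matrix whose entries are independent discrete complex random variables, possibly with different distributions. Bourgain, Vu and Wood proved that if the entries are ``$p$-bounded of exponent $r$'' and lie in a suitable generalized arithmetic progression, then the matrix is singular with probability at most $(p^{1/r}+o(1))^n$.

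We give a short, self-contained proof of a stronger statement: the probability is at most $(p+o(1))^n$ whenever no entry takes any one value with probability greater than $p$. For random signs this recovers Tikhomirov's bound $(1/2+o(1))^n$.

We keep the row-swapping method of Kahn, Koml\'os and Szemer\'edi, and replace the Structure Theorem of Tao and Vu by three second-moment lemmas. The proof uses no Fourier analysis, no Freiman-type theorem, no reduction to a finite field and no nets.
\end{abstract}

\section{Introduction}

Let $N_n$ be an $n$ by $n$ matrix with independent discrete complex entries. How likely is $N_n$ to be singular? The most studied example is the matrix $M_{\pm1,n}$ of independent uniform signs, in which two given rows agree with probability $2^{-n}$. Koml\'os \cite{Kom} showed that the singularity probability tends to zero, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} bounded it by $O(.999^n)$. Tao and Vu \cite{TV1,TV2} lowered the base to $3/4+o(1)$, using a Structure Theorem that rests on Freiman's theorem. Bourgain, Vu and Wood \cite{BVW} extended that method to a large class of distributions and reached $1/\sqrt2+o(1)$ for signs. Finally, Tikhomirov \cite{Tik} proved by a geometric method that
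\begin{equation}\label{signs}
\Pr(M_{\pm1,n}\text{ is singular})=\left(\tfrac12+o(1)\right)^n .
\end{equation}

Building on \cite{Tik}, Jain, Sah and Sawhney \cite{JSS} and Hu, Song and Wu \cite{HSW} found the exact asymptotics when the entries are copies of one fixed, finitely supported real random variable. These results do not contain the main theorem of \cite{BVW}, where the entries are complex and their distributions may vary with the position and with $n$. For entries with different distributions and only a bound on the largest atom, exponential estimates with an unspecified base are known; see \cite[Theorem~1.4]{BVW} and \cite{HKS,Pol}. For the full statement of the main theorem of \cite{BVW} we know of no proof other than the original.

The purpose of this paper is to give a simple one. It shows that
\begin{equation}\label{bound}
\Pr(N_n\text{ is singular})\le (p+o(1))^n
\end{equation}
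as soon as every entry takes every value with probability at most $p$. Under this assumption, \cite[Corollary~3.3]{BVW} gives $(\sqrt p+o(1))^n$ for entries in a set of bounded size. The base in \eqref{bound} is best possible, since a row may vanish with probability $p^n$.

As in \cite{KKS,TV2,BVW}, we bound the probability that the rows span a subspace $V$ by guessing vectors of $V$ and swapping them for rows. This works if the guesses land in $V$ much more often than a row does. Usually it is enough to freeze a few coordinates of a row. If freezing does not help, we call $V$ exceptional. This is the case for which \cite{TV2,BVW} need the Structure Theorem. We show instead that guesses supported on a large set $I$ of coordinates reveal all but $O(1)$ dimensions of $V\cap\C^I$. With this information one can write down a short list containing, modulo $V$, multiples of many of the remaining coordinate vectors. Guessing from the list gives the required gain.

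\begin{remark}[Sources of the ideas]
Row swapping and the division into three ranges come from \cite{KKS,TV1}, and the division into exceptional and unexceptional spaces comes from \cite{TV2}. Working with the row most likely to lie in $V$, and swapping in vectors with a block of zeros, are ideas of \cite{BVW}. Tracking the $\ell^2$ norm of a distribution as coordinates are added, and locating coefficients in a level set of that distribution, are central in \cite{Tik}. The use of sumset growth for anticoncentration goes back to Hal\'asz \cite{Hal}, who applied it on the Fourier side. Counting and container arguments replace structure theorems in \cite{FJLS,CMMM}. A gain from large codimension, similar in spirit to Lemma~\ref{codim}, is obtained by Fourier methods in \cite{HKSS,Pol}. None of the results of these papers is used below.
\end{remark}

Section~\ref{S:thm} states the general theorem, and Section~\ref{S:cor} deduces the theorem of \cite{BVW} and other corollaries. After a short reduction in Section~\ref{S:red}, Section~\ref{S:pf} proves the general theorem apart from the exceptional case. That case is settled in Section~\ref{S:exc}, using three lemmas proved in Section~\ref{S:lem}.

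\section{The general theorem}\label{S:thm}

\begin{theorem}\label{main}
Let $0<p<1$. Let $N_n$ be an $n$ by $n$ matrix with independent entries $\alpha_{ij}$, each taking finitely many complex values and satisfying $\max_x\Pr(\alpha_{ij}=x)\le p$. Then
\[
\Pr(N_n\text{ is singular})\le (p+o(1))^n,
\]
where the $o(1)$ term depends only on $p$ and $n$.
\end{theorem}

\begin{remark}
The field $\C$ may be replaced by any integral domain of characteristic zero, because a finitely generated subring of such a domain embeds in $\C$.
\end{remark}

\section{Some corollaries of Theorem~\ref{main}}\label{S:cor}

In \cite[Definition~2.1]{BVW}, a random variable $\alpha$ is \emph{$p$-bounded of exponent $r$} if
\begin{equation}\label{atom}
\max_x\Pr(\alpha=x)\le p
\end{equation}
and if, in addition, $|\E e^{2\pi i\alpha t}|^r\le\E e^{2\pi i\beta t}$ for all real $t$, where $\beta$ is a symmetric random variable subject to some further conditions. For complex $\alpha$, these requirements are placed on the image of $\alpha$ under certain homomorphisms to finite fields.

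\begin{corollary}[{\cite[Theorem~2.2]{BVW}}]
Fix $0<p<1$ and a positive integer $r$. Suppose that the entries of $N_n$ are independent, lie in a generalized arithmetic progression in $\C$ of rank $O(1)$ and size at most $n^{o(n)}$, and are $p$-bounded of exponent $r$. Then $\Pr(N_n\text{ is singular})\le(p^{1/r}+o(1))^n$.
\end{corollary}

\begin{proof}
The entries take finitely many values. If an image of $\alpha$ satisfies \eqref{atom}, then so does $\alpha$. Hence Theorem~\ref{main} applies, and $p\le p^{1/r}$.
\end{proof}

The case $p=1/2$ of Theorem~\ref{main} gives \eqref{signs}. The results of \cite{BVW} on partially random matrices also follow, with no restriction on the number of fixed rows.

\begin{corollary}
Suppose that $k$ rows of $N_n$ are fixed and linearly independent, and that the other entries are as in Theorem~\ref{main}. Then $\Pr(N_n\text{ is singular})\le(p+o(1))^{n-k}$ as $n-k\to\infty$.
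\end{corollary}

\begin{proof}
As in \cite[Section~3.4]{BVW}, permute rows and columns to obtain $\left(\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right)$, where $(A\ B)$ consists of the fixed rows and $A$ is invertible. Condition on $C$ and apply Theorem~\ref{main} to $D-CA^{-1}B$.
\end{proof}

\section{A reduction to entries with few values}\label{S:red}

Let $S$ be a finite set containing all values of all entries. The distributions on $S$ that satisfy \eqref{atom} form a polytope, and the singularity probability is an affine function of the distribution of any one entry. So we may replace the distributions, one at a time, by vertices of the polytope without decreasing this probability.

A vertex has at most one mass strictly between $0$ and $p$, since otherwise mass could be moved in both directions between two points. Its nonzero masses therefore equal $p$ or $1-p\lfloor1/p\rfloor$. Thus, for some $q=q(p)>0$, we may assume:
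\begin{center}
\emph{every value taken by an entry is taken with probability between $q$ and $p$.}
\end{center}
In particular, each entry takes at least $2$ and at most $1/q$ values.

\section{Proof of the main theorem (Theorem~\ref{main})}\label{S:pf}

Fix $0<\epsilon<1-p$. Choose $0<\gamma<1/3$ with $p^{1-3\gamma}\le p+\epsilon$, and put $m=\lfloor\gamma n\rfloor$. We will choose a large constant $K$ depending on $p$ and $\epsilon$, and then a small constant $0<\delta\le1/4$. Constants in $O(\cdot)$ may depend on $p,\epsilon,q,\gamma,K$, \emph{but not on $\delta$}. We take $n$ large in terms of all these constants.

\subsection{Notation and preliminaries}

Let $X_1,\dots,X_n$ be the rows of $N_n$ and let $R$ be their span. For a subspace $V\subseteq\C^n$, put
\[
\kappa(V)=\max_{1\le i\le n}\Pr(X_i\in V).
\]
Thus $\kappa(R)$ is this deterministic function evaluated at the random subspace $R$. For $I\subseteq[n]=\{1,\dots,n\}$, let $x_I$ be the vector $x$ with its coordinates outside $I$ set to zero, and let $\C^I$ be the space of such vectors. The standard basis is $e_1,\dots,e_n$.

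When one row $X=(\xi_1,\dots,\xi_n)$ is under discussion, $\Omega_j$ denotes the set of values of $\xi_j$. We write $\Omega=\Omega_1\times\dots\times\Omega_n$ and $\Omega_I=\{x_I:x\in\Omega\}$, so that $|\Omega|\le q^{-n}$. Given also a subspace $V$, let $\pi:\C^n\to\C^n/V$ be the quotient map, and define
\[
f_I(t)=\Pr(\pi X_I=t)\qquad(t\in\C^n/V).
\]
For a finitely supported real function $f$ on a vector space, put $\norm f^2=\sum_tf(t)^2$ and $\partial_uf(t)=f(t+u)-f(t)$.

We need two standard facts. The first is Odlyzko's observation \cite{Odl}. If $Z\in\C^k$ has independent coordinates satisfying \eqref{atom}, then every subspace $W\subseteq\C^k$ satisfies
\begin{equation}\label{odl}
\Pr(Z\in W)\le p^{k-\dim W},
\end{equation}
because some $\dim W$ coordinates determine all the others on $W$. The second is the identity
\begin{equation}\label{var}
\E\norm H^2-\norm{\E H}^2=\tfrac12\E\norm{H-H'}^2
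\end{equation}
for independent copies $H,H'$ of a random element of a Hilbert space. For $j\notin I$, the function $H=f_I(\,\cdot-\xi_j\pi e_j)$ has norm $\norm{f_I}$ and mean $f_{I\cup\{j\}}$. Therefore
\begin{equation}\label{drop}
\norm{f_I}^2-\norm{f_{I\cup\{j\}}}^2\ge q^2\norm{\partial_{a\pi e_j}f_I}^2
\qquad\text{for all }a\in\Omega_j-\Omega_j.
\end{equation}

We split the event $R\ne\C^n$ into three ranges according to the size of $\kappa(R)$.

\begin{lemma}[Small concentration]\label{small}
$\Pr\big(R\ne\C^n,\ \kappa(R)\le(p+\epsilon)^n\big)\le n(p+\epsilon)^n$.
\end{lemma}

\begin{proof}
If $R\neq\C^n$, then some row $X_i$ lies in the span of the other rows, and that span is $R$. Condition on the other rows and sum over $i$.
\end{proof}

\begin{lemma}[Large concentration]\label{large}
Let $k=\lceil16q^{-2}\delta^{-4}\rceil$. Then $\Pr(R\ne\C^n,\ \kappa(R)\ge\delta)\le kn^kp^{n-k}$.
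\end{lemma}

\begin{proof}
Suppose that a subspace $V$ and a row $X$ satisfy $\Pr(X\in V)\ge\delta$. For each $I$, this probability is an average of values of $f_I$, so $f_I(t)\ge\delta$ for some $t$. If $u\ne0$, the points $t+\ell u$ with integer $0\le\ell\le2/\delta$ are distinct, and there are more than $2/\delta$ of them. So $f_I<\delta/2$ at one of them, which forces $\norm{\partial_uf_I}\ge\delta^2/4$.

Now start from $\norm{f_\emptyset}^2=1$ and add the coordinates one at a time. By \eqref{drop}, each $j$ with $e_j\notin V$ lowers $\norm{f_I}^2$ by at least $q^2\delta^4/16$. Hence there are at most $k$ such $j$.

Consequently, on the event in the lemma, a nonzero linear form vanishing on $R$ involves at most $k$ coordinates. Then some column of $N_n$ lies in the span of $k-1$ other columns. Apply \eqref{odl} and the union bound.
\end{proof}

\begin{proposition}[Medium concentration]\label{medium}
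For a suitable $\delta>0$,
\[
\Pr\big((p+\epsilon)^n<\kappa(R)<\delta\big)\le O(n^2)\,p^n.
\]
\end{proposition}

The three bounds sum to at most $(p+2\epsilon)^n$ for large $n$. Since $\epsilon$ is arbitrary, Theorem~\ref{main} follows once Proposition~\ref{medium} is proved.

\subsection{The medium range}

From now on, fix a row $X$ and a number $\rho$ with $(p+\epsilon)^n\le\rho\le\delta$. Let
\[
\cV=\{V:\ \Pr(X\in V)\ge\rho,\ \kappa(V)\le2\rho\}.
\]
As $X$ runs over the $n$ rows and $\rho$ runs over $O(n)$ dyadic values, these classes cover the medium range.

\begin{definition}
A space $V\in\cV$ is \emph{exceptional} if
\begin{equation}\label{exc}
f_I(t)\le K\rho\qquad\text{for all $t$ and all $I$ with }|I|\ge n-2m.
\end{equation}
Otherwise it is \emph{unexceptional}.
\end{definition}

Proposition~\ref{medium} is an immediate consequence of the next two lemmas.

\begin{lemma}[Unexceptional spaces]\label{unexc}
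If $K$ is large enough, then $\Pr(R\in\cV\text{ is unexceptional})\le p^n$.
\end{lemma}

\begin{lemma}[Exceptional spaces]\label{except}
If $\delta$ is small enough in terms of $p,\epsilon,K$, then
\[
\Pr(R\in\cV\text{ is exceptional})\le p^n.
\]
\end{lemma}

Both are proved with the following form of the swapping argument of \cite{KKS}. We say that a list of vectors \emph{fits} $V$ if the vectors are linearly independent and lie in $V$.

\begin{lemma}[Swapping]\label{swap}
Let $\cV'\subseteq\cV$ and $\theta>0$. Suppose that a random list of $d$ vectors fits each $V\in\cV'$ with probability at least $\theta$. Then $\Pr(R\in\cV')\le2^n(2\rho)^d/\theta$.
\end{lemma}

\begin{proof}
Sample the list independently of $N_n$. The event that $R\in\cV'$ and the list fits $R$ has probability at least $\theta\Pr(R\in\cV')$. On this event, the list can be completed to a basis of $R$ by rows $X_i$, $i\in T$, where $|T|\le n-d$.

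Fix $T$, and condition on the list and on these rows. Their span is now determined. If it belongs to $\cV'$, then it contains all the remaining rows, of which there are at least $d$, with probability at most $(2\rho)^d$. Summing over $T$ gives $\theta\Pr(R\in\cV')\le2^n(2\rho)^d$.
\end{proof}

To produce such lists we use the following fact, which is seen by exposing the copies one at a time.
\begin{equation}\label{sample}
\parbox{.85\textwidth}{If $\Pr(Z\in V\setminus W)\ge\sigma$ for every subspace $W\subseteq V$ with $\dim W<d$, then $d$ independent copies of $Z$ fit $V$ with probability at least $\sigma^d$.}
\end{equation}

\subsection{The unexceptional case}

\begin{proof}[Proof of Lemma~\ref{unexc}]
If $V$ is unexceptional, there are $I$ with $|I|\ge n-2m$ and $w\in\Omega$ such that $Z=X_I-w_I$ satisfies $\Pr(Z\in V)>K\rho$. Fix one of the at most $(2/q)^n$ pairs $(I,w)$, and let $\cV'$ consist of the $V\in\cV$ for which this inequality holds. If $\dim W<m$, then \eqref{odl}, applied in $\C^I$, gives
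\[
\Pr(Z\in W)\le p^{n-3m}\le(p+\epsilon)^n\le\rho.
\]
By \eqref{sample}, $m$ independent copies of $Z$ fit each $V\in\cV'$ with probability at least $((K-1)\rho)^m$. Lemma~\ref{swap} and a sum over $(I,w)$ give the bound $(4/q)^n(2/(K-1))^m$. This is at most $p^n$ if $K$ is large in terms of $p,q,\gamma$.
\end{proof}

The value of $K$ is now fixed.

\section{The exceptional case}\label{S:exc}

The following three lemmas take the place of the Structure Theorem. The first says that no space of large codimension carries much of the probability of an exceptional space.

\begin{lemma}[Bounded codimension]\label{codim}
There is a positive integer $c=O(1)$ with the following property. Let $V$ be exceptional, let $|I|\ge n-m$, and let $w\in\Omega$. If a subspace $W\subseteq V\cap\C^I$ satisfies $\Pr(X_I-w_I\in W)\ge\rho/4$, then $\dim W\ge|I|-c$.
\end{lemma}

The second says that, for a suitable $I$, many coordinates outside $I$ give almost periods of $f_I$.

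\begin{lemma}[Many coordinates are almost periods]\label{many}
There is a constant $C_0=O(1)$ with the following property. For each exceptional $V$ there are a set $I$ with $|I|\ge n-m$, a point $w\in\Omega$ with $f_I(\pi w_I)\ge\rho/2$, a set $J'\subseteq[n]\setminus I$ of size $s=\lceil m/4\rceil$, and nonzero numbers $a_j\in\Omega_j-\Omega_j$ for $j\in J'$, such that each $u=a_j\pi e_j$ satisfies
\begin{equation}\label{period}
f_I(\pi w_I+u)\ge\rho/4\qquad\text{and}\qquad\norm{\partial_uf_I}^2\le C_0\rho/n.
\end{equation}
\end{lemma}

The third says that such almost periods are scarce. The trivial bound on their number is $1/h$, and the improvement is the source of our gain.

\begin{lemma}[There are few almost periods]\label{few}
Let $f$ be a finitely supported probability distribution on a finite-dimensional complex vector space $G$. For $t\in G$ and $h,\eta>0$, the set
\[
B=\{u\in G:\ f(t+u)\ge h,\ \norm{\partial_uf}^2\le\eta h\}
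\]
has at most $1+4\eta^{1/3}/h$ elements.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{except}]
There are $e^{O(n)}$ possibilities for the data $I,w,J',(a_j)$ in Lemma~\ref{many}. Fix one, and let $\cV'$ be the set of exceptional spaces for which it satisfies the conclusion of that lemma. Put
\[
d=|I|-c,\qquad\Delta=\Omega_I+\Omega_I-\Omega_I-\Omega_I.
\]
Then $0\in\Omega_I-\Omega_I\subseteq\Delta\subseteq\C^I$ and $|\Delta|\le q^{-4n}$.

\medskip\noindent\emph{The candidates.}
Let $X'$ be an independent copy of $X$. For any subspace $U\subseteq\C^n$, let $L(U)$ be the set of $y\in\Omega_I$ such that
\[
\Pr(X_I-y\in U)\ge\frac\rho4
\quad\text{and}\quad
2\Pr(X_I-X_I'\in U)-2\Pr(X_I-X'_I-y+w_I\in U)\le\frac{C_0\rho}n.
\]
Every vector tested for membership here lies in $\Delta$, so $L(U)$ depends only on $U\cap\Delta$. Expanding the square in \eqref{period} shows that these two conditions are exactly \eqref{period} for $u=\pi(y-w_I)$, with $\pi$ and $f_I$ taken modulo $U$. So Lemma~\ref{few}, with $h=\rho/4$ and $\eta=4C_0/n$, shows that $L(U)$ meets at most
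\[
b=1+16(4C_0/n)^{1/3}/\rho
\]
cosets of $U$. Note that $\rho b\le2\delta$ for large $n$.

\medskip\noindent\emph{The guesses.}
We generate $d+s$ vectors by a procedure that does not depend on $V$.
\begin{enumerate}
\item Take independent copies $Z_1,\dots,Z_d$ of $X_I-w_I$.
\item Choose $c$ elements of $\Delta$ uniformly and independently. Let $U$ be the span of these elements and $Z_1,\dots,Z_d$.
\item Independently for each $j\in J'$, choose uniformly one of the cosets of $U$ that meet $L(U)$, and let $y_j$ be a point of $L(U)$ in it. (If $L(U)$ is empty, let $y_j=w_I$.) Put $Z'_j=a_je_j+w_I-y_j$.
\end{enumerate}

Fix $V\in\cV'$. We have $\Pr(X_I-w_I\in V)\ge\rho/2$. If $W\subseteq V$ and $\dim W<d$, then Lemma~\ref{codim}, applied to $W\cap\C^I$, gives $\Pr(X_I-w_I\in W)<\rho/4$. By \eqref{sample}, the vectors $Z_1,\dots,Z_d$ fit $V$ with probability at least $(\rho/4)^d$.

Suppose that they do. They lie in $V\cap\Delta$, whose span has dimension at most $|I|=d+c$. So Step~2 produces $U=\Span(V\cap\Delta)$ with probability at least $|\Delta|^{-c}$. In that case $U\subseteq V$ and $U\cap\Delta=V\cap\Delta$, and hence $L(U)=L(V)$.

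Suppose that this happens too, and let $j\in J'$. By the first inequality in \eqref{period}, some $y\in\Omega_I$ has $\pi y=\pi w_I+a_j\pi e_j$ in $\C^n/V$. By both inequalities, $y\in L(V)=L(U)$. With probability at least $1/b$ we have $y_j\in y+U$, and then $Z_j'\in V$. Moreover, $Z'_j$ is the only one of the $d+s$ vectors whose $j$th coordinate is nonzero, so linear independence is preserved.

Thus the $d+s$ vectors fit $V$ with probability at least $(\rho/4)^d|\Delta|^{-c}b^{-s}$. Lemma~\ref{swap} gives
\[
\Pr(R\in\cV')\le2^n8^d|\Delta|^c(2\rho b)^s\le e^{O(n)}(4\delta)^{m/4}.
\]
Summing over the data costs another factor $e^{O(n)}$. The implied constants do not depend on $\delta$, so the total is at most $p^n$ when $\delta$ is small enough.
\end{proof}

\section{Proofs of the three lemmas}\label{S:lem}

\begin{proof}[Proof of Lemma~\ref{codim}]
Let $\cE$ be the event $X_I-w_I\in W$. For $j\in I$, translate and rescale $\xi_j$ to a variable $Y_j$ with $\E Y_j=0$ and $\E|Y_j|^2=1$. Each value has probability at least $q$, so $|Y_j|^2\le1/q$.

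On $\cE$, the vector $(Y_j)_{j\in I}$ lies in a fixed affine image of $W$. The Hermitian matrix with entries $\E(Y_i\overline{Y_j}\mid\cE)$ therefore has rank at most $\dim W+1$. After the identity matrix is subtracted, it has the eigenvalue $-1$ at least $|I|-\dim W-1$ times. Writing $h_{ij}=Y_i\overline{Y_j}-\one_{i=j}$, we obtain
\begin{equation}\label{HS}
|I|-\dim W-1\le\sum_{i,j\in I}|\E(h_{ij}\mid\cE)|^2.
\end{equation}

The variables $h_{ij}$ with $i\le j$ are pairwise orthogonal. Indeed, for two different pairs, some index occurs in only one of them, and averaging over that coordinate gives zero. Also $\E|h_{ij}|^2\le1/q$.

For $T\subseteq I$ with $|T|\le m$, put $g_T=\Pr(\cE\mid X_T)/\Pr(\cE)$. Since $W\subseteq V$, condition \eqref{exc} for the set $I\setminus T$ gives $g_T\le4K$. As $\E g_T=1$, we get $\E g_T^2\le4K$. For $i,j\in T$ we have $\E(h_{ij}\mid\cE)=\E(h_{ij}g_T)$, so Bessel's inequality yields
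\[
\sum_{i,j\in T}|\E(h_{ij}\mid\cE)|^2\le2\sum_{\substack{i,j\in T\\ i\le j}}|\E(h_{ij}g_T)|^2\le\frac{8K}q.
\]
Divide $I$ into $O(1)$ blocks of size at most $m/2$, and let $T$ run over the unions of two blocks. These sets cover all pairs $i,j$, so the right side of \eqref{HS} is $O(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{many}]
For $J\subseteq[m]$, write $I=[n]\setminus J$ and $F_J(x)=f_I(-\pi x_J)$. Then $F_J(X)=\Pr(X\in V\mid X_J)$, so $\E F_J(X)\ge\rho$. By \eqref{exc}, both $f_I$ and $F_J$ are at most $K\rho$. Hence
\[
\Phi(J)=\frac{\norm{f_I}^2}{\rho}+\frac{\E F_J(X)^2}{\rho^2}
\]
lies between $0$ and $K+K^2$. Put $\lambda=2(K+K^2)/m=O(1/n)$, and choose $J\subseteq[m]$ to minimize $\Phi(J)-\lambda|J|$. Comparison with $[m]$ shows that $|J|\ge m/2$. Comparison with $J\setminus\{j\}$ shows that $\Phi(J)-\Phi(J\setminus\{j\})\le\lambda$ for each $j\in J$.

Let $X^{(j)}$ be $X$ with its $j$th coordinate resampled. Averaging $F_J(X)$ over $\xi_j$ gives $F_{J\setminus\{j\}}(X)$. Apply \eqref{drop} to the first term of $\Phi$. Apply \eqref{var} to the second, conditionally on the coordinates other than $\xi_j$. For all $j\in J$ and $a\in\Omega_j-\Omega_j$, we find
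\begin{equation}\label{both}
\frac{q^2}\rho\norm{\partial_{a\pi e_j}f_I}^2+\frac1{2\rho^2}\E\big(F_J(X)-F_J(X^{(j)})\big)^2\le\lambda.
\end{equation}
This gives the second inequality in \eqref{period} for every such $j$ and $a$.

Call $j\in J$ \emph{bad} for $x\in\Omega$ if $F_J(x)\ge\rho/2$ but some change of $x_j$ within $\Omega_j$ makes $F_J$ less than $\rho/4$. Resampling makes that change with probability at least $q$. So \eqref{both} shows that $j$ is bad for $X$ with probability at most $32\lambda/q$, and the expected number of bad indices is $O(1)$. On the other hand, $\Pr(F_J(X)\ge\rho/2)\ge1/(2K)$, because $F_J(X)\le K\rho$ has mean at least $\rho$. Hence some $w\in\Omega$ has $F_J(w)\ge\rho/2$ and only $O(1)$ bad indices.

Since $f_I(-\pi w_J)>0$, and $F_J$ ignores the coordinates in $I$, we may change $w_I$ so that $\pi w_I=-\pi w_J$. Then $f_I(\pi w_I)\ge\rho/2$. Let $J'\subseteq J$ consist of $s$ indices that are not bad for $w$. For $j\in J'$, choose $w_j'\in\Omega_j\setminus\{w_j\}$ and put $a_j=w_j-w_j'$. Then
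\[
f_I(\pi w_I+a_j\pi e_j)=F_J(w-a_je_j)\ge\rho/4,
\]
which is the first inequality in \eqref{period}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{few}]
Let $k=|B|$, and assume that $k\ge2$. Since $f\ge h$ on $t+B$, we have $k\le1/h$. The function
\[
g(z)=\frac1k\sum_{u\in B}f(z+u)
\]
is a probability distribution with $g(t)\ge h$. For $v\in B$ and any $z$, the Cauchy--Schwarz inequality gives
\[
|g(z+v)-g(z)|\le\norm{\partial_vf}/\sqrt k\le\sqrt{\eta h/k}.
\]
Put $\ell=\lfloor\frac12\sqrt{hk/\eta}\rfloor$, and let $\ell B$ be the set of sums of $\ell$ elements of $B$, with $0B=\{0\}$. Then $g\ge h/2$ on $t+\ell B$, so $|\ell B|\le2/h$.

Order $G$ lexicographically, as a real vector space. For any finite nonempty $A\subseteq G$, the subsets $A+\min B$ and $\max A+B$ of $A+B$ have just one point in common. Hence $|A+B|\ge|A|+k-1$, and by induction $|\ell B|\ge\ell(k-1)$. Together with $k\le1/h$, this gives
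\[
\tfrac12\sqrt{h(k-1)/\eta}\;(k-1)\le(\ell+1)(k-1)\le3/h.
\]
So $(h(k-1))^{3/2}\le6\sqrt\eta$, and therefore $k-1\le4\eta^{1/3}/h$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\end{document}
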